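\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\miss}{miss}
\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{On the number of Tverberg partitions in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any $3q-2$ points in the plane have at least $(1-o(1))((q-1)!)^2$ Tverberg partitions into $q$ parts. Thus Sierksma's conjecture is asymptotically true for $d=2$, whether or not $q$ is a prime power. The proof combines a stability version of the Boros--F\"uredi theorem with a randomized application of Sperner's Lemma.
\end{abstract}

\section{Introduction}

The following theorem was proved for the plane by Birch \cite{Bir59} in 1959, and for all dimensions by Tverberg seven years later.

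\begin{thm}[\cite{Tve66}]
Let $q\ge2$ and $d\ge1$. Every set $X$ of $(d+1)(q-1)+1$ points in $\R^d$ can be split into $q$ parts whose convex hulls have a common point.
\end{thm}

Let $T(X)$ be the number of these unordered \emph{Tverberg partitions}. If $X$ consists of $d+1$ small clouds of $q-1$ points at the vertices of a simplex and one point at its center, then $T(X)=((q-1)!)^d$. In 1979, Sierksma proposed that no set has fewer.

\begin{conj}[\cite{Sie79}]\label{conj}
$T(X)\ge((q-1)!)^d$ for every such set $X$.
\end{conj}

Equality holds for many other configurations \cite{Whi17,BLN17}. Apart from $q=2$ and $d=1$, the only confirmed case is that of seven points in the plane \cite{Hel08b,Sob26}. Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ93} obtained a lower bound for prime $q$ by equivariant topology, and Hell \cite{Hel07} extended it to prime powers. Recently M.~and P.~Blagojevi\'c \cite{BB26} gave a bound of this type for all $q$. In the plane these bounds are asymptotically weaker than Hell's bound $(q-2)!$ from \cite{Hel08a}, which is improved to $4(q-2)!$ in \cite{Sob26}. That is roughly the square root of the conjectured number. We determine the planar minimum asymptotically.

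\begin{thm}\label{main}
There is a constant $C$ such that for all $q\ge2$, every set $X$ of $3q-2$ points in the plane satisfies
\[T(X)\ \ge\ \bigl(1-Cq^{-1/15}\bigr)\,((q-1)!)^2 .\]
\end{thm}

\begin{table}[h]
\begin{center}
\begin{tabular}{l|l|l}
Lower bound for $d=2$ & Range & Reference\\ \hline
$q^{(1/2+o(1))q}$ & prime powers; all $q$ & \cite{VZ93,Hel07}; \cite{BB26}\\
$(q-2)!$; \ $4(q-2)!$ & $q\ge3$ & \cite{Hel08a}; \cite{Sob26}\\
$(1-o(1))((q-1)!)^2$ & all $q$ & Theorem \ref{main}\\
$((q-1)!)^2$ & $q\le3$, open otherwise & \cite{Hel08b,Sob26}
\end{tabular}
\caption{Sierksma's problem in the plane}
\end{center}
\end{table}

Our second result says that sets with few Tverberg partitions resemble Sierksma's example.

\begin{thm}\label{stab}
There is a constant $C$ such that the following holds for large $q$. Let $X$ be a set of $3q-2$ points in general position in the plane with $T(X)\le e^s((q-1)!)^2$, where $s\ge0$. Put $\mu:=C(s+\log^{13}q)$. Then there are sets $A_1,A_2,A_3\subset X$ with pairwise disjoint convex hulls and $q-1-\mu\le|A_i|\le q-1$, and a generic point $o$, such that all but at most $\mu(q-1)^2$ triples in $A_1\times A_2\times A_3$ are counterclockwise triangles containing $o$.
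\end{thm}

For large $q$, Sierksma's exact inequality therefore holds for every planar set in general position that lacks this structure. For the remaining sets we do not remove the error term, so Conjecture \ref{conj} itself stays open. Unlike \cite{VZ93,Hel07}, we do not treat continuous maps.

Theorem \ref{stab} is proved in Section \ref{sec3}. It starts from the argument of Boros and F\"uredi \cite{BF84} that a deepest point lies in $2/9$ of all triangles; see also \cite{Buk06}. Counting perfect matchings by the entropy of a fractional one is an idea known from \cite{CK09}.

Theorem \ref{main} is proved in Section \ref{sec4}. Here one intersection point is not enough: in the examples of \cite{BLN17} the partitions are spread over $(q-1)^2$ points. As in \cite{VZ93,Hel07}, we find a Tverberg partition in a random family and bound the probability of each outcome, but our family is adapted to $X$. The use of Sperner's Lemma resembles that in rental harmony \cite{Su99}. The patterns of Section \ref{sec4} are the sectors of max-plus convexity, in which the analogue of Conjecture \ref{conj} is a theorem of Gaubert and Meunier \cite{GM10}.

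\section{Preliminaries}

Throughout, $k:=q-1$ is large and $X$ is a set of $3k+1$ points in the plane. Implied constants are absolute, and indices in $\{1,2,3\}$ are read modulo $3$. A sufficiently small perturbation creates no new Tverberg partition. So we assume \emph{general position}: no three points of $X$ are collinear, and no point outside $X$ lies on three lines spanned by $X$. A point is \emph{generic} if it lies on no such line.

Put $[p,x,y]:=\det(x-p,y-p)$. We say that $y$ is \emph{left} or \emph{right} of $px$ if this number is positive or negative, respectively. An ordered triple $(x,y,w)$ \emph{surrounds} $p$ if $[p,x,y]$, $[p,y,w]$ and $[p,w,x]$ are non-negative, and \emph{strictly} so if they are positive. A non-collinear triple surrounds $p$ exactly if it is counterclockwise and its convex hull contains $p$.

The \emph{depth} of $p$ for a probability measure is the least measure of a closed halfplane containing $p$. The points of maximal depth form a convex set.

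\medskip\noindent{\bf Standard tools.} We use four classical results.
\begin{itemize}
\item \emph{Centerpoint theorem.} Every finite $A\subset\R^2$ has a point $a\in\R^2$ such that each closed halfplane containing $a$ contains at least $|A|/3$ points of $A$.
\item \emph{Kakutani's theorem.} A map with closed graph from a compact convex subset of $\R^n$ to its non-empty convex subsets has a fixed point.
\item \emph{Sperner's Lemma.} Let three vertices cut the boundary of a triangulated disc into closed arcs $1,2,3$. Label all vertices by $1,2,3$ so that label $i$ does not occur on arc $i$. Then some triangle carries all three labels.
\item \emph{Bernstein's inequality.} A sum of independent variables of absolute value at most $K$ and total variance $V$ falls $\lambda$ or more below its mean with probability at most $\exp(-\lambda^2/(2V+2K\lambda))$.
\end{itemize}

\begin{lem}[\cite{Bir59}]\label{birch}
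Let $o$ be generic and $Z\subset X$ with $|Z|=3m$. Suppose every line through $o$ that avoids $X$ has at least $m$ points of $Z$ on each side. Then $Z$ splits into $m$ triangles containing $o$.
\end{lem}

\begin{proof}
Number $Z$ cyclically around $o$ and take the triples $\{z_j,z_{j+m},z_{j+2m}\}$. Each side of such a line contains $m$ consecutive points, hence a point of every triple.
\end{proof}

The next lemma is a standard switching estimate.

\begin{lem}\label{switch}
Let $U_1,U_2,U_3$ be disjoint sets of size $\ell\ge2$. Forbid $b$ pairs joining different $U_i$, at most $\Delta\le\ell/10$ at each point. Then at least $\ell!^2\bigl(1-\frac1{\ell-4\Delta}\bigr)^b$ partitions into triples from $U_1\times U_2\times U_3$ have no forbidden pair inside a triple.
\end{lem}

\begin{proof}
Forbid the pairs one at a time. Take a partition that avoids the earlier pairs but uses the new one, say $\{x_1,x_2\}$ with $x_i\in U_i$. Exchange $x_2$ with the $U_2$-point of another triple. This creates four pairs, so at least $\ell-1-4\Delta$ exchanges avoid all forbidden pairs. The result determines the original partition. Hence each step destroys at most a fraction $1/(\ell-4\Delta)$ of the partitions.
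\end{proof}

\section{The reduction to three clouds}\label{sec3}

We need two lemmas. The first is a stability version of the Boros--F\"uredi theorem.

\begin{lem}\label{bf}
Let $\nu$ be a probability measure on $\R^2$ with positive density, and let $p$ have maximal depth. Write $6(\frac1{27}+\gamma)$ for the probability that the triangle spanned by three independent $\nu$-points contains $p$. Then $p$ has depth at least $1/3$, and $\gamma\ge0$. Moreover, three rays from $p$ cut the plane into convex sectors $V_1,V_2,V_3$, in counterclockwise order, with
\[\sum_i(\nu\otimes\nu)\{(x,y)\in V_i\times V_{i+1}:[p,x,y]<0\}\le132\gamma .\]
\end{lem}

\begin{proof}
Let $\delta$ be the depth of $p$ and $\lambda:=1-2\delta$. Consider the halfplanes of mass $\delta$ with $p$ on their boundary. If their inner normals lay in an open halfplane, a small move of $p$ would increase the depth. So three of them, $H_1,H_2,H_3$, have distinct boundary lines and cover the plane. (For $\delta<1/2$ no two are opposite, and for $\delta=1/2$ all halfplanes at $p$ qualify.) In particular $\delta\ge1/3$.

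The three lines bound six sectors $S_1,S_3',S_2,S_1',S_3,S_2'$ in counterclockwise order. Here $S_i'$ is opposite to $S_i$, and $H_i$ consists of $S_i$ and its two neighbours. Comparing $H_{i+1}$ with the complement of $H_{i+2}$ gives $\nu(S_i)-\nu(S_i')=\lambda$. So $S':=S_1'\cup S_2'\cup S_3'$ has mass $\beta:=(1-3\lambda)/2$.

Let $\frac12+h(x)$ be the mass left of $px$. Then $|h|\le\lambda/2$ and $\int h\,d\nu=0$. A random triangle misses $p$ exactly if one vertex, necessarily unique, has both others on its left. This has probability $3\int(\frac12+h)^2d\nu$. Hence $\frac1{27}+\gamma=\frac1{24}-\frac12\int h^2d\nu$.

Let a ray sweep $S_i$ counterclockwise. Then $h$ goes from $\lambda/2$ to $-\lambda/2$, falling by the mass swept in $S_i$ and rising by the mass which the opposite ray sweeps in $S_i'$. Since $h^2$ agrees on opposite rays, $\int_{S_i}h^2d\nu-\int_{S_i'}h^2d\nu=\lambda^3/12$. Therefore
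\[\gamma=\frac{(1-3\lambda)^2(1+6\lambda)}{216}+\int_{S'}\Bigl(\frac{\lambda^2}4-h^2\Bigr)d\nu\ \ge\ \frac{\beta^2}{54}+\int_{S'}\Bigl(\frac{\lambda^2}4-h^2\Bigr)d\nu .\]

For $x\in S_i'$, the line $px$ cuts $S_i$ in two. Let $u(x)$ be the smaller of the two masses. The sweep shows $u\le\lambda/2-|h|+\beta$. From $\lambda/2=1/6-\beta/3$ we get $\lambda/2-|h|\le6(\lambda^2/4-h^2)+\beta/3$. Thus $\int_{S'}u\,d\nu\le6\gamma+\frac43\beta^2\le78\gamma$.

Cut each $S_i'$ by the line through $p$ that halves the mass of $S_i$. Let $V_j\subset H_j$ be the union of $S_j$ and the two adjacent pieces. Every pair counted in the statement has a point in $S'$. Those with exactly one such point have mass $\int_{S'}u\,d\nu$, and those with two have mass at most $\beta^2\le54\gamma$.
\end{proof}

Fix $z\in X$ and put $X':=X\setminus\{z\}$. Let $\mathcal B$ be a closed disc containing $X$ in its interior. Replace each $x\in X'$ by the uniform measure $\nu_x$ on a small disc around $x$ inside $\mathcal B$. By general position and compactness, we can make these discs so small that the following holds.
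\begin{quote}
$(*)$ For each $p\in\mathcal B$, at most two points can be removed from $X'$ so that no line through $p$ meets two of the remaining discs.
\end{quote}
For a $3$-subset $\tau\subset X'$, let $\pi_p(\tau)$ be the probability that independent points from its three discs span a triangle containing $p$. This is continuous in $p$. For positive weights $t=(t_x)_{x\in X'}$ put
\[t_\tau:=\prod_{x\in\tau}t_x,\qquad Q_p(t):=\sum_\tau\pi_p(\tau)\,t_\tau .\]
If $\sum t_x=1$, put $\nu_t:=(1-\frac1k)\sum t_x\nu_x+\frac1k\mathcal N$, where $\mathcal N$ is a Gaussian measure. The deepest points of $\nu_t$ lie in $\mathcal B$.

\begin{lem}\label{fix}
There are weights $t$ with $\sum t_x=1$ and $\max t_x\le30\min t_x$, and a deepest point $p$ of $\nu_t$, such that $f(\tau):=k\,\pi_p(\tau)t_\tau/Q_p(t)$ satisfies $\sum_{\tau\ni x}f(\tau)=1$ for all $x\in X'$.
\end{lem}

\begin{proof}
For $\sigma$ in the box $I:=[0,\log30]^{X'}$, let $t(\sigma)$ be the vector $(e^{\sigma_x})$ scaled to have sum $1$. The function
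\[\Phi_p(\sigma):=Q_p\bigl((e^{\sigma_x})_x\bigr)\exp\Bigl(-\frac1k\sum_x\sigma_x\Bigr)\]
is continuous, and convex in $\sigma$. Send $(\sigma,p)\in I\times\mathcal B$ to the product of the set of minimizers of $\Phi_p$ on $I$ and the set of deepest points of $\nu_{t(\sigma)}$. Kakutani's theorem gives a fixed point $(\sigma,p)$. Put $t:=t(\sigma)$.

For $y\in X'$ we have
\begin{equation}\label{deg}
\tfrac1{49}-O(1/k)\le\partial Q_p/\partial t_y\le\tfrac12 .
\end{equation}
For the lower bound, fix a point in the disc of $y$ and consider the ray from $p$ opposite to it. Take a sector of $\nu_t$-mass $1/7$ on each side of this ray. Together they have angle less than $\pi$, as $p$ has depth at least $1/3$. So one point from each sector completes a triangle containing $p$. Discarding $\mathcal N$ and repeated discs costs $O(1/k)$.

In particular $Q_p(t)>0$. The numbers $d_x:=\sum_{\tau\ni x}f(\tau)$ have average $1$, and $\partial\log\Phi_p/\partial\sigma_x=(d_x-1)/k$. If $d_x>1>d_y$, minimality forces $t_y=30t_x$. Then $\partial Q_p/\partial t_x>30\,\partial Q_p/\partial t_y$, contradicting (\ref{deg}).
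\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $t,p,f$ from Lemma \ref{fix}, and $\gamma,V_1,V_2,V_3$ from Lemma \ref{bf} for $\nu_t$. Put $Q:=Q_p(t)$ and $G:=\gamma k$. All $t_x$ have order $1/k$. Hence $Q=\frac1{27}+\gamma+O(1/k)$ and $f(\tau)=O(k^{-2})$. Note that $f$ has total mass $k$.

\medskip\noindent{\bf The three clouds.} Remove the points given by $(*)$. Choose a generic $o$ so close to $p$ that $[o,x,y]$ has the sign of $[p,x,y]$ for all remaining pairs. For the remaining triples, $\pi_p(\tau)$ is $1$ if $o\in\conv\tau$ and $0$ otherwise. In particular $o\in\conv X$.

The segments spanned by $X$ cut $\conv X$ into polygonal regions. Let $p_0$ be an extreme point of the closure of the region containing $o$. Every triangle spanned by $X$ that contains $o$ also contains $p_0$. Either $p_0\in X$, and we put $F:=\{p_0\}$, or two segments cross at $p_0$, and we let $F$ be their four endpoints.

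Let $E\subset X'$ consist of the removed points, the points of $F\cap X'$, and the at most three further points whose discs meet the rays bounding the $V_i$. Then $|E|\le9$. Put $A_i:=(X'\setminus E)\cap V_i$. These sets have disjoint convex hulls. Seen from $o$, they are three consecutive arcs, each within a halfplane. We order each of them counterclockwise.

Call $(x,y)\in A_i\times A_{i+1}$ \emph{reversed} if $[o,x,y]<0$. By Lemma \ref{bf}, the number of reversed pairs is $b=O(Gk)$. A triple in $A_1\times A_2\times A_3$ without a reversed pair surrounds $o$, so all but $O(Gk^2)$ of them do. Any other triple avoiding $E$ and containing $o$ has a reversed pair, so these triples have $f$-mass $O(G)$. Hence $|A_i|=k+O(G+1)$.

After trimming each $A_i$ to at most $k$ points, the theorem follows once we show $G=O(s+\log^{13}k)$. We work with the untrimmed sets, and we may assume that $G$ exceeds a large constant.

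\medskip\noindent{\bf Classes and types.} Put $\eta:=\log^{-3}k$. Cut the positive integers into intervals on which $\lfloor\log_{1+\eta}a\rfloor$ is constant. A point of $A_i$ has a rank from the front and a rank from the back. Two points of $A_i$ are in the same \emph{class} if their front ranks lie in a common interval and so do their back ranks. There are $O(\log^4k)$ classes, each consisting of consecutive points.

Index $A_i\times A_{i+1}$ by the front rank in $A_i$ and the back rank in $A_{i+1}$. The reversed pairs form a down-set. The intervals cut this array into a grid. Call a grid cell \emph{mixed} if it has both reversed and non-reversed pairs. Each diagonal of the grid has at most one mixed cell, so there are $O(\log^4k)$ of them. A mixed cell has a reversed pair with ranks $a,a'$, and $aa'\le b$. Its size is at most $(\eta a+1)(\eta a'+1)=O(\eta^2b+\eta k)$. So the triples with a pair in a mixed cell have $f$-mass $O(G/\log^2k+\log k)$.

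A \emph{type} is a set of three distinct classes such that every triple with one point from each contains $o$. Suppose $\tau$ avoids $E$, contains $o$, and has no pair in a mixed cell. No two of its points share a class, since the third point would form a reversed pair with exactly one of them. The sign of $[o,x,y]$ is constant on each pair of its classes. So $\tau$ belongs to a type.

\medskip\noindent{\bf Rounding.} Let $H$ be a halfplane whose boundary passes through $o$ and avoids $X$. Consider a triple containing $o$ with exactly one point $x$ in $H$. Its other two points lie on different sides of the line $ox$. So if $H\cap X'$ has $t$-weight $v$, the sum of $t_\tau$ over such triples is at most $v(1-v)^2/4\le1/27$. Consequently the triples that avoid $E$ and have two points in $H$ have $f$-mass at least
\begin{equation}\label{slack}
k-9-\frac{k}{27Q}\ \ge\ G-O(1)\ \ge\ 20 .
\end{equation}

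Order the triples of a type $\theta$ by their point in one of its three classes, forwards or backwards. For each of these six orders, set aside the first $20$ units of $f$-mass, or all of it if there is less. Scale down the rest, losing less than one unit, so that its mass is an integer $N_\theta$. Let $f'\le f$ be the resulting function on all types, extended by zero. Then $f'':=f-f'$ has integer mass
\[m=k-\sum_\theta N_\theta=O(G/\log^2k+\log^{12}k).\]

The boundary of $H$ splits at most one class of a type, since otherwise some triple of the type would lie on one side of it. So the triples of a type with two points in $H$ form an initial segment in one of the six orders. Hence the lower bound $20$ in (\ref{slack}) also holds for $f''$.

Put $m_x:=\sum_{\tau\ni x}f''(\tau)\in[0,1]$. Then $m_x=1$ on $E$, the sum of $m_x$ over each class is an integer, and
\[\sum_{x\in H}m_x\ge(m-9)+20 .\]
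Go through $A_1,A_2,A_3$ in order, and select $x$ whenever the integer part of the running sum of the $m_x$ increases at $x$. Let $Z$ consist of $E$ and the selected points. Each class contributes exactly its sum, and each arc around $o$ contributes its sum up to an error less than $1$. So $|Z|=3m$ and $|Z\cap H|\ge m+10$ for all $H$.

By Lemma \ref{birch}, $(Z\cup\{z\})\setminus F$ splits into triangles containing $o$. Adding the one or two parts formed by $F$, we split $Z\cup\{z\}$ into $m+1$ parts containing $p_0$.

\medskip\noindent{\bf Counting.} A class $c$ of size $n_c$ has $n_c':=\sum_{\theta\ni c}N_\theta$ points outside $Z$. These points can be split into $N_\theta$ triples of each type $\theta$ in $\prod_cn_c'!/\prod_\theta N_\theta!$ ways. Each way completes a different Tverberg partition.

Let $|\theta|:=\prod_{c\in\theta}n_c$. Stirling's formula and $\sum_cn_c'\log(n_c/n_c')\le3m$ give
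\[\log T(X)\ge\sum_\theta N_\theta\log\frac{|\theta|}{N_\theta}-2k-O(m+\log^{13}k).\]
By concavity, the sum is at least
\[\sum_\tau f'(\tau)\log\frac1{f'(\tau)}\ \ge\ \sum_\tau f'(\tau)\log\frac Q{kt_\tau}\ \ge\ \sum_\tau f(\tau)\log\frac Q{kt_\tau}-O(m\log k).\]
By Lemma \ref{fix} and the inequality of arithmetic and geometric means,
\[\sum_\tau f(\tau)\log\frac Q{kt_\tau}=k\log\frac Qk-\sum_x\log t_x\ \ge\ 2k\log k+k\log(27Q).\]
Since $k\log(27Q)\ge G-O(1)$, we arrive at
\[\log T(X)\ge\log k!^2+G-O(G/\log k+\log^{13}k).\]
Hence $G=O(s+\log^{13}k)$.
\end{proof}

\section{The asymptotically sharp lower bound}\label{sec4}

We may assume $T(X)\le k!^2$. Fix $A_1,A_2,A_3$ and $o$ from Theorem \ref{stab}, with $\mu=O(\log^{13}k)$. We will construct a random Tverberg partition in which no outcome has probability much larger than $1/k!^2$. Put
\[\varepsilon:=k^{-1/15},\qquad M:=k^{1/7}.\]
Points of $A_i$ have \emph{colour} $i$. From now on a \emph{triple} is an element of $A_1\times A_2\times A_3$, unless stated otherwise.

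Let $\miss(p)$ be the number of triples not surrounding $p$. Let $D$ be the convex hull of $\{p:\miss(p)\le Mk^2\}$. It is a polygon with $o$ in its interior $D^\circ$. Call a triple \emph{regular} if it surrounds all points of $D$. It then strictly surrounds all points of $D^\circ$.

\begin{lem}\label{irr}
At most $k^{2.15}$ triples are irregular.
\end{lem}

\begin{proof}
At most $\mu k^2$ triples are clockwise. Any other irregular triple has a pair $(x,x')\in A_j\times A_{j+1}$ with $[p,x,x']<0$ for some $p$ with $\miss(p)\le Mk^2$. The closed halfplane $H$ left of $xx'$ contains the triple but not $p$. So the numbers $n_i:=|A_i\cap H|$ satisfy $n_1n_2n_3\le Mk^2$.

The numbers $n_j,n_{j+1}$ determine the pair (compare \cite{SZ10}). Indeed, separate $A_j$ from $A_{j+1}$ by a vertical line. Of two distinct lines meeting both sets, one is strictly above the other on one side of the vertical line, and there the counts differ.

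Given the pair, there are at most $Mk^2/(n_jn_{j+1})$ choices for the third point. Summing gives $O(Mk^2\log^2k)$ triples.
\end{proof}

Call a point of $A_i$ \emph{heavy} if it lies in more than $k^{1.75}$ irregular triples, and \emph{light} otherwise. Let $B_i$ be the set of light points of colour $i$, and $Y:=X\setminus(B_1\cup B_2\cup B_3)$. Then $|Y|=O(k^{0.4})$. A uniformly random light triple is irregular with probability $O(k^{-0.85})$. No light point lies in $D^\circ$.

Let $a_i$ be a centerpoint of $A_i$, and $a:=(a_1,a_2,a_3)$. Every closed halfplane containing $a_i$ contains at least $k/4$ points of $B_i$. We claim that
\begin{equation}\label{cp}
[p,x,a_{i+1}]>0\quad\text{and}\quad[p,a_{i-1},x]>0\qquad\text{for }p\in D^\circ,\ x\in B_i\cup\{a_i\}.
\end{equation}
A failure for $x\in B_i$ would put $x$ in about $k^2/4$ or more irregular triples. A failure for $x=a_i$ would give a failure for some $x\in B_i$. In particular, $a$ strictly surrounds every point of $D^\circ$.

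\medskip\noindent{\bf Reversed pairs.} A pair $g=(x,x')\in B_{i+1}\times B_{i+2}$ \emph{lacks} colour $i$. It is \emph{reversed at $p$} if $[p,x,x']<0$. Let $b(p)$ be the number of such pairs. A pair is \emph{critical} if it is reversed at some point of $D$. All triples through a critical pair are irregular. So there are $O(k^{1.15})$ critical pairs, and $O(k^{0.75})$ at each point. By (\ref{cp}), a point of $D^\circ$ on the line $xx'$ lies between $x$ and $x'$.

A regular triple $w$ \emph{fits} $g$ if it stays regular when either end of $g$ replaces the entry of the same colour. Suppose $w$ fits $g$, and $g$ is reversed at $p\in D^\circ$. Then
\begin{equation}\label{flip}
p\in\conv\{x,x',w_j\}\quad\text{for both }j\ne i,
\end{equation}
and $g$ is the only reversed pair in this triangle. To see this, identify points with their angles at $p$, measured counterclockwise from $w_i$. Then $x,w_{i+1}\in(0,\pi)$ and $x',w_{i+2}\in(\pi,2\pi)$, and
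\[w_{i+2}<x+\pi<x'<w_{i+1}+\pi .\]
So $(x,w_j,x')$ strictly surrounds $p$.

\medskip\noindent{\bf Patterns.} Let $y\in Y$, and let $w$ be a light triple or $w=a$. We say that $w$ \emph{shows pattern $i$} for $y$ at $p$ if $w_{i+1}$ is left and $w_{i+2}$ is right of $py$.

Let $w$ be regular and $p\in D^\circ$ generic. Then $w$ shows exactly one pattern $i$, and $(y,w_{i+1},w_{i+2})$ surrounds $p$. As $p$ moves in $D^\circ$, the pattern changes only across the segments $yw_m$, where it switches between the two values other than $m$. Indeed, near a point of the line $yw_m$ outside this segment, the pattern is $m$. Near an inner point of the segment, $w_{m+1}$ is right and $w_{m+2}$ is left of $py$.

Now let two regular triples $w,\tilde w$ differ only in position $m$ and show different patterns at $p$. These patterns are $m+1$ and $m+2$. So $w_m,\tilde w_m$ are on different sides of $py$, and $w_{m+1}$ is on the right. Since $w_{m+1}$ follows both $w_m$ and $\tilde w_m$ by an angle less than $\pi$, we get
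\begin{equation}\label{thin}
p\in\conv\{y,w_m,\tilde w_m\}.
\end{equation}

\medskip\noindent{\bf The random choices.} We make the following choices independently.
\begin{itemize}
\item Each $y\in Y$ draws a uniform light triple $w^y$. With probability $1-\varepsilon$ we put $\tilde w^y:=w^y$. Otherwise $\tilde w^y$ arises from $w^y$ by redrawing the entry in a uniformly chosen position $m$.
\item Each critical pair $g$ is \emph{selected} with probability $1/k$. A selected pair lacking colour $i$ draws a uniform colour $j\ne i$ and a uniform light triple $w^g$.
\end{itemize}

Let $\e_1,\e_2,\e_3$ be the unit vectors of $\Z^3$, and let $\one$ be their sum. For generic $p\in D^\circ$ we define \emph{supplies}, which record the colours that an object stands in for:
\[s_y(p):=\begin{cases}\e_i&\text{if $w^y$ and $\tilde w^y$ both show pattern $i$,}\\ \one-2\e_m&\text{if their patterns differ,}\end{cases}\]
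\[s_g(p):=\begin{cases}\e_i-\e_j&\text{if $g$ is selected and reversed at $p$,}\\ 0&\text{otherwise.}\end{cases}\]
If $w^y$ or $\tilde w^y$ is irregular, we put instead $s_y:=\e_i$ for $y\in A_i$, and $s_y:=\e_1$ for uncoloured $y$. The total supply
\[S(p):=(|B_1|,|B_2|,|B_3|)+\sum_ys_y(p)+\sum_gs_g(p)\]
has coordinate sum $3k+1$.

We look for a point at which the supply is balanced. The next lemma provides the boundary condition, and it is the reason for introducing the second triples $\tilde w^y$. Let $\beta_i$ be the barycentric coordinates with respect to $a$, and put $u_i(p):=\beta_i(p)/\beta_i(o)$.

\begin{lem}\label{bdry}
With probability $1-O(1/k)$ the following holds for all generic $p\in D^\circ$ with $\miss(p)\ge(M-2)k^2$. If $u_i(p)=\max_ju_j(p)$, then $S_i(p)<\max_jS_j(p)$.
\end{lem}

\begin{proof}
The lines spanned by $X$ define $O(k^4)$ open cells, and $S$ and $\miss$ are constant on each. So it suffices to bound the failure probability by $k^{-5}$ for one point $p$ at which the $u_j$ are distinct and the segment $op$ avoids $X$. By symmetry, reflecting the plane if necessary, assume $u_1>u_2>u_3$ at $p$.

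Put $K:=96/\varepsilon$ and $L(v):=v_3-Kv_1$. If $S_1$ is the largest coordinate of $S$, then $S_1\ge k+1$ and $L(S-k\one)<0$. We show that this is unlikely. We use the following observation.
\begin{quote}
$(**)$ If a line strictly separates $o$ from $p$, then $a_2$ or $a_3$ lies strictly on the side of $o$.
\end{quote}
Otherwise there is an affine function $\varphi$ with $\varphi(o)<0<\varphi(p)$ and $\varphi(a_2),\varphi(a_3)\ge0$. But then $\varphi(p)=\sum u_i(p)\beta_i(o)\varphi(a_i)\le u_1(p)\varphi(o)<0$.

\emph{Pairs.} Let $g$ be reversed at $p$ but not at $o$. Suppose it lacks colour $1$. Applying (\ref{cp}) at the point where $g$ crosses $op$ puts both $a_2$ and $a_3$ on the side of $p$, contrary to $(**)$. So $g$ lacks colour $2$ or $3$. If it is selected, the two values of $L(s_g)$ are $K,-1$ in the first case and $K+1,1$ in the second. Thus $\mathbb E\,L(s_g)\ge1/k$. There are only $b(o)=O(\mu k)$ other pairs reversed at $p$, each with $\mathbb E\,L(s_g)\ge-O(K/k)$.

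\emph{Heavy points.} Let $y\in A_i$ be heavy. Let $r_y(p)$ be the probability that a uniform light triple is regular and does not show pattern $i$ for $y$ at $p$. Put $\xi:=L(s_y(p)-\e_i)$. Then $|\xi|=O(K)$ and $\Pr[\xi\ne0]\le2r_y(p)$. We claim
\begin{equation}\label{drift}
\mathbb E\,\xi\ \ge\ r_y(p)-O(K)\bigl(r_y(o)+k^{-0.85}\bigr).
\end{equation}
If $a$ does not show pattern $i$ at $o$, then $r_y(o)\ge1/5$ by the centerpoint property, and (\ref{drift}) is trivial. So assume that it does.

The triple $a$ shows pattern $j$ at $p'\in D^\circ$ exactly if $p'$ is interior to $\conv\{y,a_{j+1},a_{j+2}\}$. This means that $\beta_j(y)/\beta_j(p')$ is strictly the largest of the three such ratios. In passing from $o$ to another point $p'$ of $op$, the ratios are divided by $u_1(p')>u_2(p')>u_3(p')$. Hence:
\begin{itemize}
\item[(a)] if $i\ne1$, then $a$ shows pattern $1$ nowhere on $op$;
\item[(b)] if $i=3$, then $a$ shows pattern $3$ at $p$.
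\end{itemize}
We deduce a third fact.
\begin{itemize}
\item[(c)] If $i\ne1$ and a regular light triple $w$ shows pattern $i$ at $o$, then it does not show pattern $1$ at $p$.
\end{itemize}
Otherwise its pattern switches from some $j$ to $1$ at a point where $op$ crosses the segment $yw_m$, with $\{j,m\}=\{2,3\}$. Just after the crossing we are in the triangle $yw_jw_m$. So $w_j$ is on the side of $p$ of the line $yw_m$. By regularity and (\ref{cp}), so is $a_j$. By $(**)$, $a_m$ is strictly on the other side. At a point $p'$ just after the crossing, $a_j$ and $a_m$ are therefore on the same sides of $p'y$ as $w_j$ and $w_m$, respectively. So $a$ shows pattern $1$ at $p'$, contrary to (a).

The outcomes in which $w^y$ or $\tilde w^y$ is irregular, or fails to show pattern $i$ at $o$, are covered by the error term in (\ref{drift}). We disregard them and distinguish three cases.

Let $i=1$. With probability at least $(1-\varepsilon)r_y(p)$, up to the error term, the two triples are equal and $\xi\ge K$. The only possible negative value of $\xi$ is $-1$, and it has probability at most $2r_y(p)$. This gives (\ref{drift}).

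Let $i=2$. By (c), $s_y$ is $\e_2$, $\e_3$ or $\one-2\e_1$, so $\xi$ is $0$, $1$ or $K+1$. It is at least $1$ whenever $w^y$ does not show pattern $2$. This gives (\ref{drift}).

Let $i=3$. By (c), $s_y$ is $\e_3$, $\e_2$ or $\one-2\e_1$, so $\xi$ is $0$, $-1$ or $K$. The value $-1$ has probability at most $r_y(p)$. Condition on $w^y$ showing pattern $2$, an event that depends only on $w_1^y$ and $w_3^y$. Then $\tilde w^y$ shows pattern $3$ if position $1$ is redrawn, the new point is left of $py$, and $w_2^y$ is right of $py$. By (b) and the centerpoint property, this has probability at least $\frac\varepsilon3\cdot\frac14\cdot\frac14=2/K$. So up to the error term, $\mathbb E\,\xi\ge2r_y(p)-r_y(p)$. This proves (\ref{drift}).

\emph{Summation.} Put $\Lambda:=b(p)/k+\sum_yr_y(p)$, the sum being over heavy points. Among the triples not surrounding $p$:
\begin{itemize}
\item $O(k^{1.8})$ have at least two heavy points;
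\item at most $k^2(r_y(p)+O(k^{-0.85}))$ have $y$ as their only heavy point;
\item at most $kb(p)$ are light.
\end{itemize}
Hence $\Lambda\ge M-3$. On the other hand, $\miss(o)\le\mu k^2$ gives $\sum_yr_y(o)=O(\mu)$.

Up to a term of size $O(K\mu)$, the quantity $L(S-k\one)$ is the sum of the independent variables $\xi$ and $L(s_g)$. These have size $O(K)$ and total variance $O(K^2\Lambda)$. Their total mean is at least $\Lambda-O(K\mu)$, and $K\mu=o(M)$. By Bernstein's inequality, $L(S-k\one)<0$ has probability at most $\exp(-\Omega(\Lambda/K^2))\le\exp(-\Omega(k^{1/105}))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call the random choices \emph{good} if the conclusion of Lemma \ref{bdry} holds and moreover:
\begin{itemize}
\item all $w^y$ and $\tilde w^y$ are regular, and $w^g$ fits $g$ for every selected $g$;
\item at most $k^{0.4}$ pairs are selected;
\item the ends of the selected pairs and all drawn points are distinct.
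\end{itemize}
The expected number of selected pairs is $O(k^{0.15})$. A random triple fails to fit a given pair with probability $O(k^{-0.25})$. The expected number of incidences between two selected pairs is $O(k^{1.15+0.75-2})$. Among $O(k^{0.4})$ drawn points and ends, a further coincidence has probability $O(k^{-0.2})$. So the choices are good with probability $1-O(k^{-0.1})$. We now turn good choices into a Tverberg partition.

\medskip\noindent{\bf The intersection point.} Every boundary point of $D$ is a limit of generic points with $\miss>Mk^2$. By general position, the values of $\miss$ at generic points near a given point differ by at most $2k^2$. So $\miss\ge(M-2)k^2$ at all generic points near $\partial D$.

Shrink $D$ slightly towards $o$ by a generic factor, obtaining $D'\subset D^\circ$. Three rays from $o$ cut $\partial D'$ into arcs on which $u_1$, $u_2$ and $u_3$, respectively, is maximal. Triangulate $D'$ finely with generic vertices, including the ends of these arcs. Label each vertex by the index of a largest coordinate of $S$; that coordinate is at least $k+1$. By Lemma \ref{bdry}, Sperner's Lemma applies.

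Passing to the limit, we obtain a point $p\in D^\circ$ with the following property. For each $i$, there are generic points arbitrarily close to $p$ with $S_i\ge k+1$. We choose one such $p$ by a fixed rule.

\medskip\noindent{\bf The partition.} Each $y\in Y$ forms a \emph{special part}:
\begin{itemize}
\item $\{y\}$, if $p=y$;
\item $\{y,v\}$, if $p$ is an inner point of a segment from $y$ to an entry $v$ of $w^y$ or $\tilde w^y$;
\item $\{y,w^y_{i+1},w^y_{i+2}\}$, if both triples show pattern $i$ near $p$;
\item $\{y,w_m^y,\tilde w_m^y\}$, if they show different patterns near $p$.
\end{itemize}
A selected pair $g$ forms the special part $g$ if $p$ lies on $g$, the special part $g\cup\{w_j^g\}$ if it is reversed at $p$, and no part otherwise. These parts are disjoint. By (\ref{flip}) and (\ref{thin}), their convex hulls all contain $p$.

Let $n\in\Z^3$ count the light points of a special part by colour. Near $p$, the corresponding supply is at most $\one-n$ in every coordinate. For triangles this is an equality. For $\{y\}$ and for $g$ it is immediate. For $\{y,v\}$ with $v\in B_l$, we need the $l$-th coordinate of $s_y$ to be at most $0$. It can be $1$ only if one of the two triples shows pattern $l$. Since pattern $l$ does not involve position $l$, the triple containing $v$ would then also show it, or else the triples differ in another position and both contain $v$. Either way a triple containing $v$ shows pattern $l$ near $p$, which is impossible.

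Let $n_0=O(k^{0.4})$ be the number of special parts, and put $\ell:=k+1-n_0$. By the choice of $p$, the number of unused light points of colour $i$ is
\[|B_i|+\sum_{\text{special parts}}(1-n_i)-n_0\ \ge\ \ell .\]
By general position, all special parts are triangles, except for one singleton or at most two segments. So at most $3k+1-(3n_0-2)=3\ell$ points are unused. Hence exactly $\ell$ points of each colour are unused, and the exception consists of one singleton or exactly two segments.

Split the unused points, uniformly at random, into triples without a pair reversed at $p$. These triples surround $p$, so we obtain a Tverberg partition into $k+1$ parts. Put $b:=b(p)=O(k^{1.15})$. By Lemma \ref{switch} with $\Delta=O(k^{0.75})$, the number of possible splittings is at least
\begin{equation}\label{compl}
\ell!^2\Bigl(1-\frac{1+O(k^{-0.25})}k\Bigr)^b=(1-O(k^{-0.1}))\,\ell!^2\Bigl(1-\frac1k\Bigr)^b .
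\end{equation}

\medskip\noindent{\bf The probability of an outcome.} Fix a possible outcome $P$. Its singleton or its two segments determine $p$. Its special parts are the parts other than light triples with three different colours. Put $B:=\min_i|B_i|=k-O(k^{0.4})$. To obtain $P$, the following independent events must occur.
\begin{itemize}
\item For a triangle $\{y,v,v'\}$ with $y\in Y$, either $v,v'$ are entries of $w^y$, or, if they have the same colour, $\{v,v'\}=\{w^y_m,\tilde w^y_m\}$. The probability is at most $B^{-2}$ in both cases, as $2\varepsilon\le1$.
\item For a light special triangle, its unique reversed pair is selected and draws the third point. The probability is at most $B^{-2}$.
\item For a segment $\{y,v\}$, the point $y$ draws $v$. A light segment is selected. The probability is at most $(1+\varepsilon)/B$ in both cases.
\item None of the other pairs reversed at $p$ is selected. The probability is at most $(1-1/k)^{b-n_0}$.
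\end{itemize}
Together these events have probability at most
\[(1+\varepsilon)^2B^{-2(n_0-1)}(1-1/k)^{b-n_0}.\]
Divide by (\ref{compl}), and use $n_0-1=k-\ell$ and $k!\le\ell!\,k^{k-\ell}$. This gives
\[\Pr[P]\ \le\ (1+O(\varepsilon))\Bigl(\frac kB\Bigr)^{2(k-\ell)}\frac1{k!^2}\ =\ \frac{1+O(\varepsilon)}{k!^2}.\]
These probabilities sum to $1-O(k^{-0.1})$. Therefore $T(X)\ge(1-O(k^{-1/15}))\,k!^2$. Increasing $C$ covers the small values of $q$.
\end{proof}

\end{document}
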